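\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Hypercontractivity on Sparse Grassmannians:\\ Bounded-Degree Expanders Beyond Simplicial Complexes}
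\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The proof of the 2-2 Games Conjecture rests on hypercontractivity for the Grassmannian, a very dense poset of subspaces. Simplicial high dimensional expanders are hypercontractive and sparse, but they lack its linear structure. We show that one can have both. For every prime power $q$, dimension $d$, and $\gamma>0$, we construct explicit complexes of $d$-dimensional subspaces of $\F_q^N$ in which every link is a $\gamma$-expander, a $1-\gamma$ fraction of all points appear, and each point lies in a number of subspaces independent of $N$. This proves a conjecture of Dikstein, Dinur, Filmus, and Harsha (2018).

We then prove hypercontractivity on the low levels of every Grassmannian complex with local expansion $1/4$, and characterize its non-expanding sets. This gives a bounded-degree analog of the Grassmann expansion theorem of Khot, Minzer, and Safra. Finally, we take up the question of Bafna, Hopkins, Kaufman, and Lovett of whether simplicial complexes and Grassmannians are special. Among regular geometric posets, we show that they are the only strong expanders.
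\end{abstract}

\section{Introduction}
Hypercontractivity says that low-degree functions have well-behaved higher moments. On many domains it holds only for \emph{pseudorandom} functions. The best known example is the Grassmannian, where Khot, Minzer, and Safra (KMS) \cite{KMS} proved that pseudorandom sets expand almost perfectly, and so completed the proof of the 2-2 Games Conjecture. The Grassmannian is an expensive object: it has about $q^{dN}$ faces of dimension $d$ on about $q^N$ points. Bafna, Hopkins, Kaufman, and Lovett (BHKL) \cite{BHKL} and Gur, Lifshitz, and Liu \cite{GLL} showed that hypercontractivity does not require density, by proving it on simplicial high dimensional expanders (HDX). BHKL asked what happens on other expanding posets, and conjectured that simplicial complexes and the Grassmannian are special.

Behind this question lies a more basic one. Bounded-degree HDX are sparse models of the complete complex. Does the Grassmannian have such a model at all? Dikstein, Dinur, Filmus, and Harsha (DDFH) \cite{DDFH} conjectured that it does. A spectral theory of these objects has since been developed \cite{KT,GHKLZ}, but the constructions we know of achieve either bounded degree \cite{KT} or arbitrarily good expansion \cite{Gol}, and never both. In this work we prove the conjecture of DDFH and extend hypercontractivity to the resulting complexes.

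\subsection{Contributions}
\paragraph{Bounded-Degree Grassmannians:} Our main result sparsifies the Grassmannian to $O(q^N)$ subspaces, keeping almost all of its points and making every link an arbitrarily good expander. The construction is elementary. Its points are matrices over a truncated polynomial ring, and its faces come from subgroups that are also affine subspaces.

\paragraph{Hypercontractivity:} On the Grassmannian, a set can fail to expand because its members contain a common vector (a \emph{zoom-in}) or lie in a common hyperplane (a \emph{zoom-out}). We give an intrinsic definition of a zoom which specializes to the notions of both KMS and BHKL, and prove Bonami's Lemma for functions that are sparse in all zooms. We also show that the definition is the right one: a set has a non-expanding subset exactly when it is dense in a zoom.

\paragraph{Classification:} Simplicial and Grassmannian complexes are both glued together from lattices of flats of matroids. We show that a regular poset of this kind with strong enough expansion must be one of the two.

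\section{Background}\label{sec:background}
Fix a prime power $q$. A $d$-dimensional \textbf{Grassmannian complex} is a finite poset $X$ in which any two elements have a meet, and the elements below each maximal element form a copy of the lattice of subspaces of $\F_q^d$. It is \textbf{embedded} if it is the downward closure of a family of $d$-dimensional subspaces of some $\F_q^N$. We write $X(j)$ for the faces of dimension $j$, and call $1$-faces \textbf{points} and $d$-faces \textbf{top faces}. We regard each top face as a vector space.

The complex comes with a distribution of full support on $X(d)$. A uniformly random flag in a random top face then induces distributions on all levels, and all expectations and norms refer to these. Let $C_k$ be the space of real functions on $X(k)$. The \textbf{Up} and \textbf{Down operators} $U_{k-1}:C_{k-1}\to C_k$ and $D_k:C_k\to C_{k-1}$ are conditional expectations along the flag. We call $U_{k-1}D_k$ the \textbf{lower walk}.

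The \textbf{link} $X_a$ consists of the faces containing $a$, with the conditional distribution. It is a Grassmannian complex of dimension $d-\dim a$, but we keep measuring dimensions in $X$, so that $X_a(k)\subseteq X(k)$. For $f\in C_k$, we write $\E_{X_a}[f]$ for its mean on $X_a(k)$, and $\E_{[a,b]}[f]$ for its uniform average over the set $[a,b]$ of $k$-faces between $a$ and $b$.

For $a\in X(j)$ with $j\le d-2$, let $M_a$ be the walk on $X_a(j+1)$ which moves up to a random $(j+2)$-face, and then down to a \emph{different} $(j+1)$-face containing $a$. We call $X$ a \textbf{$\gamma$-local-spectral expander} if every $M_a$ has norm at most $\gamma$ on functions of mean zero.

DDFH use a global notion. A graded poset is a \textbf{$\gamma$-eposet} if there are numbers $r_j,\delta_j$ with
\begin{equation}\label{eq:eposet}
\norm{D_{j+1}U_j-r_jI-\delta_jU_{j-1}D_j}\le\gamma\qquad(1\le j<d).
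\end{equation}
A $\gamma$-local-spectral expander satisfies this with $r_j=\frac{q-1}{q^{j+1}-1}$ and $\delta_j=1-r_j$. Indeed, the quadratic form of the operator in \eqref{eq:eposet} is then $\delta_j\E_{a\in X(j-1)}\big[\ip{f,M_af}_{X_a}-\E_{X_a}[f]^2\big]$.

\section{Results}
\subsection{Bounded-Degree Grassmannians}
DDFH conjectured that for all $q,d,\gamma$ there are arbitrarily large embedded complexes with $|X|=O(|X(1)|)$ which satisfy \eqref{eq:eposet} with the parameters above. We prove a stronger statement.

\begin{theorem}[Bounded-Degree Grassmannians]\label{thm:main}
For every prime power $q$, $d\ge3$, and $0<\gamma\le1/2$, there is $\Delta\le\exp\big((q^d/\gamma)^{O(d)}\big)$ such that the following holds. For all $N$ in an infinite arithmetic progression, there is a $d$-dimensional complex $X$ embedded in $\F_q^N$, with uniformly weighted top faces, such that:
\begin{enumerate}
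\item $X$ is a $\gamma$-local-spectral expander.
\item Every point lies in at most $\Delta$ top faces, which can be listed in time polynomial in $N$.
\item $X(1)$ contains at least a $1-\gamma$ fraction of the one-dimensional subspaces of $\F_q^N$.
\end{enumerate}
\end{theorem}

The starting observation is the following. If $\mathcal A$ is a linear space of matrices in which all products vanish, then $1+t\mathcal A$ is both a group and an affine space. Fix a family of such spaces. Their cosets cover a congruence subgroup of $\SL_n(\K[t]/t^m)$ by affine spaces, and the picture around a point does not change as $m$ grows. It remains to choose the spaces $\mathcal A$ so that this fixed picture expands, for which we use a square-zero version of Golowich's low-rank matrices \cite{Gol}, and to turn affine spaces into linear ones, for which we multiply by scalars from an extension field.

\subsection{Hypercontractivity}
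A Grassmannian complex need not have a preferred ambient space, so we define zoom-outs inside its faces.

\begin{definition}[Zooms and Pseudorandomness]\label{def:zoom}
An \textbf{$i$-zoom} consists of a face $a$ of dimension at most $i$ and, for each top face $T\ge a$, a face $a\le\beta(T)\le T$ of codimension at most $i$ in $T$. A function $f\in C_k$ is \textbf{$(\eps,i)$-pseudorandom} if for every $i$-zoom
\[
\E_{T\in X_a(d)}\,\E_{[a,\beta(T)]}[f^2]\le\eps\norm f_\infty^2 .
\]
When $f$ is the indicator of a set, we call the left-hand side the density of the set in the zoom.
\end{definition}
The full Grassmannian has one top face, and there these are the zooms of KMS. The definition also makes sense on a simplicial complex. There, for $d\ge2ik$, the interval $[a,\beta(T)]$ contains at least half of $[a,T]$, so up to a factor of two we recover BHKL's condition that $f^2$ is sparse in links.

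Our Fourier levels are the $q$-analog of BHKL's Bottom-Up Decomposition. Let $\mu(b,a)=(-1)^sq^{\binom s2}$, where $s=\dim a-\dim b$, be the M\"obius function of the subspace lattice. For $f\in C_k$ set
\begin{equation}\label{eq:levels}
f_{\le i}(v)=\sum_{a\le v,\ \dim a\le i}\ \sum_{b\le a}\mu(b,a)\,\E_{X_b}[f].
\end{equation}
M\"obius inversion gives $f_{\le k}=f$. We work in the range
\begin{equation}\label{eq:range}
1\le i\le k,\qquad 0<\eps\le1,\qquad d\ge C_0\,ik\,\big(i+\log_q(1/\eps)\big),
\end{equation}
where $C_0$ is a large absolute constant. All constants in $O(\cdot)$ below are absolute.

\begin{theorem}[Hypercontractivity]\label{thm:hyper}
Let $X$ be a $d$-dimensional Grassmannian $\frac14$-local-spectral expander, and assume \eqref{eq:range}. Every $(\eps,i)$-pseudorandom $f\in C_k$ satisfies
\[
\E[f_{\le i}^4]\le q^{O(i^2)}\eps\norm f_2^2\norm f_\infty^2 .
\]
\end{theorem}
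The constant does not depend on $k$, and it matches the bound of Ellis, Kindler, and Lifshitz \cite{EKL} for the dense case, which our proof uses inside each top face.

\subsection{Applications}
For a nonempty $S\subseteq X(k)$, let $\Phi(S)$ be the probability that the lower walk leaves $S$ in one step from a random face of $S$.

\begin{theorem}[Characterizing Non-Expansion]\label{thm:expansion}
Let $X$ be as in Theorem~\ref{thm:hyper}, assume \eqref{eq:range} with $i<k$, and let $S\subseteq X(k)$ be nonempty.
\begin{enumerate}
\item If $S$ has density at most $\eps$ in every $i$-zoom, then every nonempty $S'\subseteq S$ has
\[
\Phi(S')\ge1-q^{-(i+1)}-q^{O(i^2)}\eps^{1/3}.
\]
\item Otherwise, some nonempty $S'\subseteq S$ has $\Phi(S')\le1-\eps^4q^{-5i}/256$.
\end{enumerate}
\end{theorem}
On an embedded complex, the lower walk moves along the subgraph of the Grassmann graph induced by $X(k)$. Theorems~\ref{thm:main} and~\ref{thm:expansion} therefore give a sparse version of the KMS theorem.

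\begin{corollary}
For all $q$ and $\delta>0$ there are $i$ and $\eps>0$ such that the following holds. For every $k>i$ and infinitely many $N$, the Grassmann graph of $k$-dimensional subspaces of $\F_q^N$ has an explicit induced subgraph $X(k)$, with $\Theta_{q,k,\delta}(q^N)$ vertices and degree independent of $N$, in which every $(\eps,i)$-pseudorandom set has expansion at least $1-\delta$.
\end{corollary}

\subsection{Classification}
Call a finite poset \textbf{regular geometric} of dimension $d$ if any two elements have a meet, the elements below each maximal element form a geometric lattice of rank $d$, and all elements of rank $j$ cover the same number $R_j$ of elements. Its random flag starts from a distribution of full support on maximal elements and takes uniform steps down. It is \textbf{$\gamma$-non-lazy} if $U_{j-1}D_j(y,y)\le\gamma$ for all $1\le j<d$ and $y\in X(j)$.

\begin{theorem}[Classification]\label{thm:class}
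Let $X$ be a regular geometric poset of dimension $d\ge4$ which is a $\gamma$-non-lazy $\gamma$-eposet, with any parameters $r_j,\delta_j$. If $\gamma\le R_d^{-3}/100$, then $X$ is a simplicial complex or a Grassmannian complex over some $\F_q$. In both cases it is a $17R_d\gamma$-local-spectral expander.
\end{theorem}
This answers the question of BHKL for regular geometric posets. The two known types are special because there are no others. Every strong enough eposet in this class is then hypercontractive, by \cite{BHKL} in the first case, and by Theorem~\ref{thm:hyper}, in the range \eqref{eq:range}, in the second.

\section{Discussion}
\subsection{Open Problems}
The main question we leave open is whether sparse Grassmannians can shorten PCPs. Our zoom-outs are chosen face by face, and we do not show that they come from subspaces of the ambient space. That would call for a linearity test of low soundness. The role of covers in simplicial agreement testing \cite{BM,DD} suggests that spectral expansion alone will not provide one.

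The degree in Theorem~\ref{thm:main} is a large constant, and it would be useful to reduce it. Theorem~\ref{thm:hyper} says nothing about levels $k$ close to $d$, where a different notion of zoom-out is needed. Finally, Theorem~\ref{thm:class} does not cover arbitrary weighted posets.

\subsection{Related Work}
\paragraph{Sparse Grassmannians:} Kaufman and Tessler \cite{KT} proved a trickling-down theorem for Grassmannian complexes. They also built bounded-degree examples from simplicial HDX, whose expansion is a constant that does not tend to zero. Golowich \cite{Gol} obtained arbitrarily good expansion from low-rank matrices, with degree growing with the number of points. Later work \cite{DLW,Mao} develops the related abelian Cayley complexes, where the goal is to have few points relative to the ambient dimension.

The use of elementary matrices over truncated polynomial rings, with trickling down for global expansion, comes from the simplicial construction of Kaufman and Oppenheim \cite{KO}. We analyze links by the method of angles between subgroups of Dymara and Januszkiewicz \cite{DJ} and Ershov and Jaikin-Zapirain \cite{EJ}.

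\paragraph{Hypercontractivity:} Hopkins \cite{Hop25,Hop26} sharpened and extended the simplicial theory of \cite{BHKL,GLL}. On general eposets, Gaitonde et al.\ \cite{GHKLZ} bound the expansion of pseudorandom sets by second moment methods, with a loss that grows with $k$. The passage between subspaces and matrices that we use goes back to \cite{BKS}. Transferring a dense theorem through the top faces of an HDX is a standard strategy \cite{DK,DH}. Our additional step is to show that the best zoom-out has concentrated density, by a restriction argument in the spirit of \cite{HL}.

\subsection{Roadmap}
Section~\ref{sec:prelims} collects known tools. Section~\ref{sec:construction} proves Theorem~\ref{thm:main}. Section~\ref{sec:local} localizes pseudorandom functions to top faces, and Sections~\ref{sec:hyper} and~\ref{sec:expansion} deduce Theorems~\ref{thm:hyper} and~\ref{thm:expansion}. Section~\ref{sec:class} proves Theorem~\ref{thm:class}.

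\section{Preliminaries}\label{sec:prelims}
For random variables $Y,Y'$, let $\cor(Y,Y')$ be the maximum of $\E[g(Y)h(Y')]$ over $g,h$ of mean zero and variance at most one. It does not increase when we apply functions to $Y$ and $Y'$. If two independent pairs are combined into one, its correlation is the larger of the two, since singular values multiply under tensor products. The norm of $M_a$ on functions of mean zero, which we denote $\lambda(M_a)$, is the correlation between the ends of a random step.

\subsection{Trickling Down and Sampling}
The first lemma is the Grassmannian form \cite{KT} of Oppenheim's theorem \cite{Opp}.

\begin{lemma}[Trickling Down]\label{lem:trickle}
Suppose $d\ge3$, $M_0$ is connected, and $\lambda(M_p)\le\lambda<1$ for all points $p$. Then $\lambda(M_0)\le\frac{\lambda}{q(1-\lambda)}$.
\end{lemma}
\begin{proof}
Let $M_0f=\nu f$ with $\norm f_2=1$ and $\nu\ne1$. For a $2$-face $y>p$, let $f_p(y)$ be the average of $f$ over the $q$ points of $y$ other than $p$. Then
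\[
\E_p\ip{f_p,M_pf_p}=\nu,\qquad \E_p\big[\E_{X_p}[f_p]^2\big]=\nu^2,\qquad \E_p\norm{f_p}_2^2=\tfrac1q+\tfrac{q-1}q\nu .
\]
Expansion of the links gives $|\nu-\nu^2|\le\lambda(1-\nu)(\nu+1/q)$. Hence $|\nu|\le\lambda(|\nu|+1/q)$.
\end{proof}

The second follows from the usual argument on variance increments (see e.g.\ \cite{CLV}).

\begin{lemma}[Sampling]\label{lem:sampling}
Let $X$ be a $\frac14$-local-spectral expander, $\dim a\le k\le\ell\le d$, and $f:X_a(k)\to\mathbb R$. Then
\[
\E_{W\in X_a(\ell)}\big(\E_{[a,W]}[f]-\E_{X_a}[f]\big)^2\le q^{4+k-\ell}\,\E_{X_a}[f^2].
\]
\end{lemma}
\begin{proof}
Passing to the link, assume $a=0$. Let $\lambda_j=\max_{x\in X(j)}\lambda(M_x)$. Lemma~\ref{lem:trickle} and induction give $\lambda_{d-2-s}\le(2+2q^s)^{-1}$. Therefore
\[
\prod_j\frac{1+q\lambda_j}{1-\lambda_j}\le\prod_{s\ge0}\Big(1+\frac{q+1}{1+2q^s}\Big)\le q\,e^{3/2}\le q^4 .
\]
Take $h\in C_\ell$, let $h_j$ be its conditional expectation on level $j$, and put $V_j=\norm{h_j}_2^2-\norm{h_{j-1}}_2^2$. In the link of $x\in X(j-1)$, the walk from level $j$ up and back down is $\frac{I+qM_x}{q+1}$. Comparing variances in this link and averaging over $x$ gives
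\[
V_j\le\frac{1+q\lambda_{j-1}}{q+1}(V_j+V_{j+1}),\qquad\text{that is,}\qquad V_j\le\frac1q\cdot\frac{1+q\lambda_{j-1}}{1-\lambda_{j-1}}V_{j+1}.
\]
Thus $V_j\le q^{4+k-\ell}V_{j+\ell-k}$ for $1\le j\le k$. Summing gives $\var(h_k)\le q^{4+k-\ell}\var(h)$. The lemma is the adjoint statement.
\end{proof}

\subsection{Angles Between Subgroups}
Fix a unitary representation of a finite group. For a subgroup $H$, let $P_H$ be the projection onto its invariant vectors. Two subgroups are \textbf{$\theta$-orthogonal} if $\norm{P_HP_{H'}-P_{\ip{H,H'}}}\le\theta$. The next two lemmas are standard \cite{DJ,EJ}, and we include their proofs.

\begin{lemma}\label{lem:pairs}
Let $\K$ be a finite field, and let $E_{uv}$ denote matrix units. In every unitary representation of the group they generate, the following pairs are $|\K|^{-1/2}$-orthogonal: $1+\K E_{12}$ and $1+\K E_{23}$ in the Heisenberg group, and $1+\K E_{12}$ and $1+\K E_{21}$ in $\SL_2(\K)$.
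\end{lemma}
\begin{proof}
For the Heisenberg group it suffices to check irreducible representations, and one-dimensional ones are immediate. The others act on $L^2(\K)$, with one subgroup acting by translations and the other by multiplication with characters. The invariant vectors are the constants and the multiples of a point mass, whose normalized inner product is $|\K|^{-1/2}$.

For $\SL_2$ it suffices to check the regular representation. The norm in question is then the second singular value of the normalized bipartite graph on nonzero $v,w\in\K^2$ with edges $\det(v,w)=1$. The number of common neighbors of $v,v'$ is $|\K|\cdot1_{v=v'}+1-1_{\K v=\K v'}$. The matrix $1_{\K v=\K v'}$ is positive semidefinite, so nontrivial singular values are at most $|\K|^{1/2}$, while the degree is $|\K|$.
\end{proof}

\begin{lemma}\label{lem:many}
If $H_1,\dots,H_r$ are pairwise $\theta$-orthogonal and generate $H$, then $\norm{P_{H_1}\cdots P_{H_r}-P_H}\le3r^{3/2}\theta$.
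\end{lemma}
\begin{proof}
We may assume $r\theta\le1/2$. Let $Q_j=I-P_{H_j}$ and $Q=\sum_jQ_j$. By Jordan's lemma on pairs of projections, the nonzero eigenvalues of $Q_j+Q_l$ are at least $1-\theta$. Hence $Q_jQ_l+Q_lQ_j\succeq-\theta(Q_j+Q_l)$. Summing gives $Q^2\succeq Q/2$, so $Q\succeq(I-P_H)/2$.

Let $\Pi=P_{H_1}\cdots P_{H_r}$. Any two of these projections commute up to $2\theta$, so $\norm{Q_j\Pi}\le2r\theta$. For a unit vector $v$,
\[
\norm{(\Pi-P_H)v}^2=\norm{(I-P_H)\Pi v}^2\le2\sum_j\norm{Q_j\Pi v}^2\le8r^3\theta^2.\qedhere
\]
\end{proof}

\subsection{The Bilinear Scheme}
Let $T$ be a vector space over $\F_q$, and let $F$ be a function of a uniformly random $\psi\in\Hom(\F_q^k,T)$. The characters of this group are indexed by $Y\in\Hom(T,\F_q^k)$. Let $F^{\le i}$ be the projection of $F$ onto characters of rank at most $i$. For $u\le\F_q^k$, the operator $\Pi_uF=\E[F\mid\psi|_u]$ projects onto the characters with $\im Y\le u$. By M\"obius inversion,
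\begin{equation}\label{eq:bilinear}
F^{\le i}=\sum_{\dim u\le i}\ \sum_{u'\le u}\mu(u',u)\,\Pi_{u'}F .
\end{equation}
An \textbf{$i$-restriction} is a set $\{\psi:\psi|_u=\psi_0|_u,\ \psi\equiv\psi_0\bmod b\}$, where $b\le T$ and $\dim u+\codim b\le i$.

\begin{theorem}[Ellis, Kindler, Lifshitz \cite{EKL}]\label{thm:EKL}
Let $i\ge1$. If the average of $F^2$ on every $i$-restriction is at most $\delta$, then $\norm{F^{\le i}}_4^4\le q^{O(i^2)}\delta\norm{F^{\le i}}_2^2$.
\end{theorem}

\section{Constructing Bounded-Degree Grassmannians}\label{sec:construction}
\subsection{The Complex}
Let $\LL$ be the smallest extension of $\F_q$ with $|\LL|\ge q^d/\gamma$. Let $\Omega\subset\LL^{d-1}$ be the set of nonzero vectors whose first nonzero coordinate is $1$, and put $n=2|\Omega|+1$. Let $\K$ be the smallest extension of $\LL$ with $3n^3|\K|^{-1/2}\le\gamma$.

Index the basis of $\K^n$ by a symbol $z$ and by symbols $\omega^+,\omega^-$ for $\omega\in\Omega$. For $x\in\LL^{d-1}$ define
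\[
J(x)=\sum_{\omega\in\Omega}\ip{\omega,x}\,E_{\omega^+\omega^-},\qquad J_r=J(e_r).
\]
The map $J$ is $\LL$-linear, and $J(x)J(y)=0$ for all $x,y$. Call $(A_1,\dots,A_{d-1})$ \textbf{admissible} if there is $h\in\GL_n(\K)$ with $A_r=hJ_rh^{-1}$ for all $r$.

\begin{lemma}\label{lem:symmetry}
For every basis $x_1,\dots,x_{d-1}$ of $\LL^{d-1}$, the tuple $(J(x_r))_r$ is admissible.
\end{lemma}
\begin{proof}
We have $(\ip{\omega,x_r})_r=c_\omega\sigma(\omega)$ for a permutation $\sigma$ of $\Omega$ and scalars $c_\omega\neq0$. Let $h$ fix $z$, send $\sigma(\omega)^-$ to $\omega^-$, and send $\sigma(\omega)^+$ to $c_\omega\omega^+$. Then $hJ_rh^{-1}=J(x_r)$.
\end{proof}

Now let $m\ge2$, which is the only parameter that grows. Put
\[
R=\K[t]/(t^m),\qquad G=\{g\in\SL_n(R):g\equiv1\bmod t\}.
\]
We view the matrix ring $M_n(R)$ as a vector space over $\F_q$.

\begin{definition}
A \textbf{frame} is a $d$-tuple
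\[
\big(s_0g,\ s_1g(1+tA_1),\ \dots,\ s_{d-1}g(1+tA_{d-1})\big),
\]
where $g\in G$, the scalars $s_0,\dots,s_{d-1}\in\LL$ are independent over $\F_q$, and $(A_r)$ is admissible. The top faces of $X$ are the $\F_q$-spans of frames.
\end{definition}
Reducing modulo $t$ shows that the vectors of a frame are independent. A frame determines the data $(g,s,A)$.

\begin{lemma}\label{lem:frames}
Every ordered basis of a top face is a frame.
\end{lemma}
\begin{proof}
Fix a frame with $A_r=hJ_rh^{-1}$. Its linear combination with nonzero coefficient vector $c\in\F_q^d$ is
\[
s(c)\,g\big(1+t\,hJ(p(c))h^{-1}\big),\qquad\text{where}\quad s(c)=\sum_{r\ge0}c_rs_r\ne0,\quad p(c)=\sum_{r\ge1}\frac{c_rs_r}{s(c)}e_r .
\]
Let $c^0,\dots,c^{d-1}$ be a basis of $\F_q^d$. The scalars $s(c^r)$ are independent over $\F_q$. The map $c\mapsto s(c)(1,p(c))$ extends to an $\LL$-linear automorphism of $\LL^d$, so the vectors $(1,p(c^r))$ are independent over $\LL$. Hence the vectors $x_r=p(c^r)-p(c^0)$, for $r\ge1$, form a basis of $\LL^{d-1}$.

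Put $g'=g(1+t\,hJ(p(c^0))h^{-1})$, which lies in $G$, and $A'_r=hJ(x_r)h^{-1}$. The tuple $(A'_r)$ is admissible by Lemma~\ref{lem:symmetry}. Since $J(x)J(y)=0$, the new basis is the frame with data $g'$, $(s(c^r))$, $(A'_r)$.
\end{proof}

In particular, the nonzero vectors lying in faces are exactly the elements of $\LL^\times G$. Moreover, choosing $g,s,A$ independently and uniformly gives a uniform ordered basis of a uniform top face. We next check that $X$ is connected.

\begin{lemma}\label{lem:connected}
The walk $M_0$ on the points of $X$ is connected.
\end{lemma}
\begin{proof}
The point spanned by $sg$ is adjacent to the point spanned by $s'g(1+tA)$ whenever $s'\notin\F_qs$ and $A$ is conjugate to $J_1$. As $-A$ is also conjugate to $J_1$, two steps can change $s$ arbitrarily and return to $g$. So it suffices to show that the group $G'$ generated by these matrices $1+tA$ equals $G$.

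For $1\le r<m$, let $\mathfrak g_r$ be the additive group of all $Y\in M_n(\K)$ such that some element of $G'$ is congruent to $1+t^rY$ modulo $t^{r+1}$. Rescaling one nonzero entry of $J_1$ gives a conjugate of $J_1$. Taking differences and conjugating, we see that $\mathfrak g_1$ contains every nilpotent matrix of rank one. These include $cE_{uv}$ and $c(E_{uu}-E_{vv}+E_{vu}-E_{uv})$ for $u\ne v$, so $\mathfrak g_1=\mathfrak{sl}_n(\K)$. Group commutators give $[\mathfrak g_r,\mathfrak g_1]\subseteq\mathfrak g_{r+1}$, and $\mathfrak{sl}_n$ is perfect for $n\ge3$. Thus every $\mathfrak g_r$ is $\mathfrak{sl}_n(\K)$.

If $g\in G$ is congruent to $1+t^rY$ modulo $t^{r+1}$, then $Y$ has trace zero. We can therefore reduce any $g\in G$ to $1$ by multiplying with elements of $G'$, one power of $t$ at a time.
\end{proof}

The expansion of links reduces to the following statement, in which $m$ does not appear.

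\begin{proposition}\label{prop:links}
Let $0\le j\le d-3$, and let $h$ be uniform in the centralizer $H$ of $J_1,\dots,J_j$ in $\GL_n(\K)$. Then
\[
\cor\big(hJ_{j+1}h^{-1},\,hJ_{j+2}h^{-1}\big)\le3n^3|\K|^{-1/2}.
\]
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Expansion.} Let $a\in X(j)$ with $1\le j\le d-2$. Condition a random frame to begin with a fixed basis of $a$. This fixes $g$, the scalars $s_0,\dots,s_{j-1}$, and $A_1,\dots,A_{j-1}$. If $v,v'$ are the next two vectors, then $(a+\ip v,a+\ip{v'})$ is a random step of $M_a$. The scalars are independent of the matrices, so
\[
\lambda(M_a)\le\max\{\cor(s_j,s_{j+1}),\ \cor(A_j,A_{j+1})\}.
\]
The second term is at most $\gamma$, by Proposition~\ref{prop:links} with $j-1$ in place of $j$. For the first, $s_j$ and $s_{j+1}$ span a uniform pair of distinct lines in $\LL/\ip{s_0,\dots,s_{j-1}}$, and each is an independent uniform lift of its line. There are more than $|\LL|q^{-j-1}$ lines, and the complete graph on $\nu$ vertices has correlation $1/(\nu-1)$. So this term is at most $q^{j+1}/|\LL|\le\gamma$. Finally, Lemmas~\ref{lem:trickle} and~\ref{lem:connected} give $\lambda(M_0)\le\frac{\gamma}{q(1-\gamma)}\le\gamma$.

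\emph{Degree.} At most $\Delta=|\LL|^d|\K|^{n^2}$ frames begin with a given vector, and they can be listed by matrix multiplication over $R$. Our choice of fields gives the stated bound on $\Delta$.

\emph{Ambient space.} All faces lie in $\LL\cdot1+tM_n(R)$. Let $V$ be the quotient of this space by $tR\,E_{zz}$. Its dimension is
\[
N=[\LL:\F_q]+(m-1)(n^2-1)[\K:\F_q].
\]
For $g\equiv1\bmod t$, the determinant is an affine function of $g_{zz}$ whose slope is a unit. Hence the other entries of $g\in G$ can be chosen freely subject to $g\equiv1\bmod t$, and they determine $g_{zz}$. It follows that the quotient map is a bijection from $\LL^\times G$ onto the vectors of $V$ with nonzero $\LL$-coordinate. Being linear, and injective on $\LL^\times G\cup\{0\}$, it embeds $X$ in $V$. The image contains at least a $1-1/|\LL|$ fraction of all points.
\end{proof}

\subsection{Proving Proposition~\ref{prop:links}}
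Let $H'$ and $H''$ be the centralizers in $H$ of $J_{j+1}$ and of $J_{j+2}$. The correlation we want to bound is $\norm{P_{H'}P_{H''}-P_H}$ in the right regular representation of $H$. We will generate $H$ by small subgroups of $H'$ and $H''$ that are pairwise almost orthogonal.

Let $\mathcal T$ be the group of invertible diagonal matrices whose entries at $\omega^+$ and $\omega^-$ agree for every $\omega$. It commutes with every $J_r$. Call the following square-zero matrices \textbf{roots}, where $\omega\ne\eta$ range over $\Omega$.
\begin{center}
\begin{tabular}{l|l}
root & commutes with $J_r$\\\hline
$E_{\omega^+z}$ and $E_{z\omega^-}$ & always\\
$E_{z\omega^+}$ and $E_{\omega^-z}$ & if $\omega_r=0$\\
$L_{\omega\eta}=E_{\omega^+\eta^+}+E_{\omega^-\eta^-}$ & if $\omega_r=\eta_r$
\end{tabular}
\end{center}
We say that a group \emph{contains} a square-zero matrix $x$ if it contains the subgroup $1+\K x$.

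Suppose $x^2=y^2=yx=0$. Then $E_{12}\mapsto x$, $E_{23}\mapsto y$, $E_{13}\mapsto xy$ defines a homomorphism from the Heisenberg group. Taking commutators, we get in this case:
\begin{equation}\label{eq:comm}
\text{a group that contains $x$ and $y$ also contains $xy$.}
\end{equation}

\begin{claim}\label{claim:orth}
The group $\mathcal T$ and the root subgroups lying in $H$ are pairwise $|\K|^{-1/2}$-orthogonal.
\end{claim}
\begin{proof}
The group $\mathcal T$ normalizes each root subgroup, so it is $0$-orthogonal to it. For two roots $x,y$, either $xy=0$, or $yx=0$, or $y$ is the transpose of $x$. (When exactly one of them is some $L_{\omega\eta}$, use that $L_{\omega\eta}$ has zero row and column at $z$.) In the first two cases the pair is a homomorphic image of the Heisenberg pair of Lemma~\ref{lem:pairs}. In the third it is a copy of the $\SL_2$ pair.
\end{proof}

Write $\bar\omega=(\omega_1,\dots,\omega_j)$.

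\begin{claim}\label{claim:H}
The group $H$ is generated by $\mathcal T$ and the following roots:
\begin{enumerate}
\item[(a)] $E_{\omega^+z}$ and $E_{z\omega^-}$ for all $\omega$,
\item[(b)] $E_{z\omega^+}$ and $E_{\omega^-z}$ for $\bar\omega=0$,
\item[(c)] $L_{\omega\eta}$ for $\bar\omega=\bar\eta\ne0$.
\end{enumerate}
\end{claim}
\begin{proof}
All of these lie in $H$. Split the basis into $B_1=\{\omega^+:\bar\omega\ne0\}$, $B_3=\{\omega^-:\bar\omega\ne0\}$, and the remainder $B_2$, which includes $z$. The images of $J_1,\dots,J_j$ span $\ip{B_1}$, and their common kernel is $\ip{B_1\cup B_2}$. So any $h\in H$ is block upper triangular, say with diagonal blocks $h_1,h_2,h_3$.

Commuting with $J_1,\dots,J_j$ now means that $(h_1)_{\omega\eta}\,\bar\eta=(h_3)_{\omega\eta}\,\bar\omega$ for all $\omega,\eta$ with $\bar\omega,\bar\eta\neq0$. Both vectors have first nonzero coordinate $1$. Hence $h_1=h_3$, and its $(\omega,\eta)$ entry vanishes unless $\bar\omega=\bar\eta$.

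Every such $h_1$ is produced by $\mathcal T$ and (c). The roots in (a) and (b) are $E_{uz}$ for $u\in B_1\cup B_2$ and $E_{zv}$ for $v\in B_2\cup B_3$, with $u,v\ne z$. By \eqref{eq:comm} they yield $E_{uv}$ for all such $u\ne v$. These generate all block upper triangular matrices with $h_1=h_3=1$ and $\det h_2=1$. The $z$ entry of $\mathcal T$ adjusts $\det h_2$.
\end{proof}

\begin{claim}\label{claim:gen}
The group $H$ is generated by $\mathcal T$ and the root subgroups that lie in $H'$ or in $H''$.
\end{claim}
\begin{proof}
We produce the roots of Claim~\ref{claim:H}. Those in (a) lie in $H'$.

For (b), let $\bar\omega=0$. If $\omega_{j+1}=0$, both roots lie in $H'$. Otherwise $\omega_{j+1}=1$. Let $\eta=e_{j+1}\in\Omega$. Then $H''$ contains $E_{z\eta^+}$ and $E_{\eta^-z}$. If $\omega\ne\eta$, then $H'$ contains $L_{\eta\omega}$ and $L_{\omega\eta}$, and we apply \eqref{eq:comm} to
\[
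E_{z\eta^+}L_{\eta\omega}=E_{z\omega^+},\qquad L_{\omega\eta}E_{\eta^-z}=E_{\omega^-z}.
\]

For (c), obtain $\zeta$ from $\omega$ by replacing coordinate $j+2$ with $\eta_{j+2}$. Since $\bar\omega\ne0$, we have $\zeta\in\Omega$. If $\zeta=\omega$ then $H''$ contains $L_{\omega\eta}$, and if $\zeta=\eta$ then $H'$ does. Otherwise $H'$ contains $L_{\omega\zeta}$ and $H''$ contains $L_{\zeta\eta}$, and we apply \eqref{eq:comm} to $L_{\omega\zeta}L_{\zeta\eta}=L_{\omega\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
List the subgroups of Claim~\ref{claim:gen}, starting with those in $H'$, and let $\Pi$ be the product of their projections. There are at most $n^2$ of them. By Claim~\ref{claim:orth} and Lemma~\ref{lem:many}, $\norm{\Pi-P_H}\le3n^3|\K|^{-1/2}$. The ordering gives $P_{H'}P_{H''}-P_H=P_{H'}(\Pi-P_H)P_{H''}$.
\end{proof}

\section{Localizing Pseudorandom Functions}\label{sec:local}
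In this section and the next two, $X$ is any Grassmannian $\frac14$-local-spectral expander, \eqref{eq:range} holds, and $\norm f_\infty=1$. Put $B=q^{ik}/\eps\ge2$. Call a quantity \textbf{negligible} if it is at most $B^{O(i)}q^{-\Omega(d)}$. Since $q^d\ge B^{C_0i}$, a large $C_0$ makes each negligible quantity below smaller than $B^{-100}$.

We would like to apply Theorem~\ref{thm:EKL} in each top face. The difficulty is that Definition~\ref{def:zoom} controls zooms only on average over top faces. A $k$-face lies in as many as $q^{ik}$ links of dimension $i$, so Markov's inequality and a union bound would lose a factor depending on $k$. We need concentration. For $a\le W$ with $\dim a\le i$, let
\[
Z(a,W)=\max\big\{\E_{[a,b]}[f^2]:\ a\le b\le W,\ \dim W-\dim b\le i\big\}.
\]
Pseudorandomness says that $\E_{T\in X_a(d)}Z(a,T)\le\eps$ for all such $a$. We first show that $Z(a,T)$ can be estimated from a random subface.

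\begin{lemma}\label{lem:descend}
Let $T\ge a$ be a top face, and let $W$ be a uniform face of dimension $\ell=\lfloor d/2\rfloor$ between $a$ and $T$. Then
\[
Z(a,T)\le\E_WZ(a,W)\le2Z(a,T)+\eps .
\]
\end{lemma}
\begin{proof}
If $b$ attains $Z(a,T)$, then $b\cap W$ has codimension at most $i$ in $W$. By symmetry, a uniform element of $[a,b\cap W]$ for a random $W$ is uniform in $[a,b]$. This gives the lower bound.

For the upper bound, divide out by $a$, and write $k',\ell'$ for the reduced dimensions. The case $k'=0$ is trivial. Define $F:T^{k'}\to[0,1]$ to be $f^2$ of the span on independent tuples, and $0$ on the others. For a uniform linear map $\phi:\F_q^{\ell'}\to T$, let
\[
Z'(\phi)=\max_{b\le\F_q^{\ell'},\ \codim b\le i}\ \E_{b^{k'}}[F\circ\phi].
\]
The map $\phi$ is injective with probability at least $3/4$, and a tuple from $b$ is independent with probability at least $3/4$. So $\E_WZ(a,W)\le2\E Z'(\phi)$, and it suffices to prove $\E Z'(\phi)\le Z(a,T)+\eps/2$. We use repeatedly that the average of a function over $b^{k'}$ is the sum of its Fourier coefficients on $(b^\perp)^{k'}$, of which there are at most $q^{ik}$.

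Let $\theta=B^{-10}$. Write $F=F_1+F_2$, where $F_1$ contains the Fourier coefficients of modulus at least $\theta$. There are at most $\theta^{-2}$ of these, and $\norm{F_2}_\infty\le2/\theta$. We have
\[
\sum_\xi|\widehat{F_2\circ\phi}(\xi)|^4=\E_{x,y,w}\big[F_2(\phi x)F_2(\phi y)F_2(\phi w)F_2(\phi(y+w-x))\big].
\]
Except with probability $q^{3k-\ell'}$, the $3k'$ vectors in $x,y,w$ are linearly independent, and then their images under a random $\phi$ are independent and uniform. So the expectation of this sum over $\phi$ is at most $\theta^2+16\theta^{-4}q^{3k-\ell'}\le2\theta^2$. Hence $F_2$ contributes at most $2q^{ik}\theta^{1/2}$ to $\E Z'(\phi)$.

Let $\Xi\subseteq T^*$ be the set of components of the characters in $F_1$, so $|\Xi|\le k\theta^{-2}$. Call $\phi$ \emph{good} if every independent set of at most $i+1$ elements of $\Xi$ stays independent after composition with $\phi$. This fails with probability at most $(|\Xi|+1)^{i+1}q^{i+1-\ell'}$, which is negligible.

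Suppose $\phi$ is good and $\codim b\le i$. The elements of $\Xi$ that vanish on $\phi(b)$ then span a space of dimension at most $i$. Let $b'\supseteq\phi(b)$ be their common kernel. An element of $\Xi$ vanishes on $b'$ exactly when it vanishes on $\phi(b)$, so
\[
\E_{b^{k'}}[F_1\circ\phi]=\E_{(b')^{k'}}[F_1]\le Z(a,T)+q^{ik}\theta .
\]
Since $Z'\le1$ always, we get $\E Z'(\phi)\le Z(a,T)+3q^{ik}\theta^{1/2}+B^{-100}\le Z(a,T)+\eps/2$.
\end{proof}

From now on let $f$ be $(\eps,i)$-pseudorandom. Call a face $a\le T$ of dimension at most $i$ \textbf{bad} for $T$ if $Z(a,T)>4\eps$. For a $k$-face $v\le T$, put $f_T(v)=0$ if $v$ contains a face that is bad for $T$, and $f_T(v)=f(v)$ otherwise.

\begin{lemma}\label{lem:prune}
We have $\E_T\E_{v\le T}\big(f(v)-f_T(v)\big)^2\le\eta\norm f_2^2$ for a negligible $\eta$.
\end{lemma}
\begin{proof}
Fix $a$. Let $\alpha=\E_{X_a}[f^2]$, and let $p$ be the probability that $a$ is bad for a random $T\in X_a(d)$. We bound $p$ in two ways.

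First, by Lemma~\ref{lem:descend}, the function $T\mapsto\E_WZ(a,W)$ dominates $Z(a,T)$ and has mean at most $3\eps$. By Lemma~\ref{lem:sampling} its variance is at most $q^{4+\ell-d}$. So $p$ is negligible by Chebyshev's inequality.

Second, each interval $[a,b]$ in the definition of $Z(a,T)$ contains at least a $q^{-ik}/2$ fraction of $[a,T]$. If $a$ is bad, then $\E_{[a,T]}[f^2]\ge1/B$. So $p\le B\alpha$ by Markov's inequality.

Cauchy--Schwarz and Lemma~\ref{lem:sampling} now give
\[
\E_{T\in X_a(d)}\big[1_{a\text{ is bad}}\,\E_{[a,T]}[f^2]\big]\le p\alpha+\sqrt{B\alpha\cdot q^{4+k-d}\alpha},
\]
which is a negligible multiple of $\alpha$. Average over $a\in X(j)$, and take a union bound over $j\le i$ and the at most $q^{ik}$ subspaces of $v$ of each dimension $j$.
\end{proof}

For $\psi\in\Hom(\F_q^k,T)$, let $F_T(\psi)=f_T(\im\psi)$ if $\psi$ is injective, and $F_T(\psi)=0$ otherwise. Note that $\E_T\norm{F_T}_2^2\le\norm f_2^2$.

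\begin{proposition}\label{prop:transfer}
\leavevmode
\begin{enumerate}
\item For every top face $T$, the average of $F_T^2$ on every $i$-restriction is at most $16\eps$.
\item Fix $u\le\F_q^k$. For a random $T$ and a uniform injective $\psi$,
\[
\E\big(\E_{X_{\psi(u)}}[f]-\Pi_uF_T(\psi)\big)^2\le\eta\norm f_2^2\qquad\text{for a negligible }\eta.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the restriction given by $\psi_0,u,b_0$. We may assume that $\psi_0$ is injective on $u$. Put $a=\psi_0(u)$ and $b=b_0+\im\psi_0$, and let $\mathcal R$ be the set of maps into $b$ that agree with $\psi_0$ on $u$. The average of $F_T^2$ on $\mathcal R$ is at most $\E_{[a,b]}[f_T^2]$. This is zero if $a$ is bad, and at most $4\eps$ otherwise.

Our restriction is a fiber of the reduction $\mathcal R\to\Hom(\F_q^k,b/b_0)$, lying over a surjection. Two surjections that agree on $u$ differ by an element of $\GL_k(\F_q)$ fixing $u$ pointwise, and $F_T$ is $\GL_k(\F_q)$-invariant. So $F_T^2$ has the same average on all nonempty fibers over surjections. These fibers make up at least a $\prod_{j\ge1}(1-q^{-j})>1/4$ fraction of $\mathcal R$.

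(2) For injective $\psi$ we have $\Pi_uF_T(\psi)=p_u\E_{[\psi(u),T]}[f_T]$, where $p_u\ge1-q^{k-d}$ is the probability that a random extension of $\psi|_u$ is injective. We may replace $p_u$ by $1$, then $f_T$ by $f$ using Lemma~\ref{lem:prune}, and then the interval by the link using Lemma~\ref{lem:sampling}. Each step costs a negligible multiple of $\norm f_2$ in $L^2$.
\end{proof}

\section{Hypercontractivity on Grassmannian Complexes}\label{sec:hyper}
\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
For a random $T$ and a uniform injective $\psi$, let
\[
e(T,\psi)=f_{\le i}(\im\psi)-F_T^{\le i}(\psi).
\]
By \eqref{eq:levels} and \eqref{eq:bilinear}, $e$ is a linear combination of the differences in Proposition~\ref{prop:transfer}(2), with coefficients of total absolute value $B^{O(1)}$. Hence $\norm e_\infty\le B^{O(1)}$, and $\norm e_2^2$ is a negligible multiple of $\norm f_2^2$. In particular $\E[e^4]\le\eps\norm f_2^2$.

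The face $\im\psi$ is distributed as a random $k$-face, and at least half of all maps are injective. By Proposition~\ref{prop:transfer}(1) and Theorem~\ref{thm:EKL},
\[
\E[f_{\le i}^4]\le8\E[e^4]+16\,\E_T\norm{F_T^{\le i}}_4^4\le q^{O(i^2)}\eps\norm f_2^2.\qedhere
\]
\end{proof}

\section{Characterizing Expansion}\label{sec:expansion}
\begin{proof}[Proof of Theorem~\ref{thm:expansion}(1)]
The function $f=1_{S'}$ is $(\eps,i)$-pseudorandom. Let $\alpha=\E[f]$, so that $(1-\Phi(S'))\alpha=\norm{D_kf}_2^2$. Applying Proposition~\ref{prop:transfer}(2) to a random hyperplane $u$ of $\F_q^k$ gives
\[
\norm{D_kf}_2^2\le\E_T\E_u\norm{\Pi_uF_T}_2^2+\eta\alpha
\]
for a negligible $\eta$. A random hyperplane contains a given subspace of dimension $r$ with probability at most $q^{-r}$. Therefore
\[
\E_u\norm{\Pi_uF_T}_2^2\le\norm{F_T^{\le i}}_2^2+q^{-(i+1)}\E[F_T].
\]
Since $F_T$ is Boolean, H\"older's inequality gives $\norm{F_T^{\le i}}_2^2\le\E[F_T]^{3/4}\norm{F_T^{\le i}}_4$. Together with Theorem~\ref{thm:EKL}, this yields $\norm{F_T^{\le i}}_2^2\le q^{O(i^2)}\eps^{1/3}\E[F_T]$. Now average over $T$.
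\end{proof}

For the converse, the subspaces $\beta(T)$ need not be related to one another, so they do not directly define a non-expanding set. We count walks that stay in $S$ instead.

\begin{proof}[Proof of Theorem~\ref{thm:expansion}(2)]
Let $S$ have density greater than $\eps$ in the zoom $(a,\beta)$. Let $L$ be the lower walk of the link on $X_a(k)$, and let $L_T$ be the lower walk within $[a,T]$. Put $P=1_SL1_S$ and $P_T=1_SL_T1_S$. These are positive semidefinite contractions with nonnegative entries. Let $\rho=\norm P$.

Lemma~\ref{lem:sampling}, applied in the links of $(k-1)$-faces, gives $\E_T\norm{L_Th-Lh}_2^2\le q^{4+k-d}\norm h_2^2$ for every $h$ on $X_a(k)$. Here the inner norm is on $[a,T]$. Using $P_T^k1-P^k1=\sum_{s<k}P_T^{k-1-s}(P_T-P)P^s1$, we get
\begin{equation}\label{eq:walks}
\E_T\ip{1,P_T^k1}\le\rho^k+kq^{2+(k-d)/2}.
\end{equation}

Fix $T$, and let $A=S\cap[a,\beta(T)]$ have density $\eps_T$ in $[a,\beta(T)]$. Its measure in $[a,T]$ is at least $\eps_Tq^{-ik}/2$. From any face of $[a,\beta(T)]$, the walk $L_T$ stays in that interval with the same probability, which is at least $q^{-i}/2$. Conditioned on this it is the lower walk of the interval, which is positive semidefinite, and so stays in $A$ with average probability at least $\eps_T$. Jensen's inequality for the spectral measure of $1_A$ gives
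\[
\ip{1,P_T^k1}\ge\ip{1_A,P_T^k1_A}\ge\Big(\frac{\eps_Tq^{-i}}2\Big)^k\,\frac{\eps_Tq^{-ik}}2\ge\Big(\frac{\eps_T^2q^{-2i}}4\Big)^k .
\]
So the left-hand side of \eqref{eq:walks} is at least $(\eps^2q^{-2i}/4)^k$. By \eqref{eq:range}, the error term is at most half of this. Hence $\rho\ge\eps^2q^{-2i}/8$.

Let $h\ge0$ be a unit eigenvector of $P$ for $\rho$. It is supported on $S$. For a random step $(v,v')$ of $L$, Cauchy--Schwarz gives
\[
\rho^2=\E[h(v)h(v')]^2\le2\,\E\min\{h(v)^2,h(v')^2\}.
\]
Integrating over the level sets of $h^2$, we find one, $S'$, in which $L$ stays with probability at least $\rho^2/2$. Finally, since $\dim a\le i<k$, a random hyperplane of a face in $X_a(k)$ contains $a$ with probability at least $q^{-i}/2$. On this event the lower walk of $X$ is $L$. Thus $1-\Phi(S')\ge q^{-i}\rho^2/4\ge\eps^4q^{-5i}/256$.
\end{proof}

\section{Classifying Expanding Posets}\label{sec:class}
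The idea is that \eqref{eq:eposet} forces most pairs of hyperplanes in a face to meet in codimension two. Regularity upgrades this to all pairs, which makes the face a modular lattice.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
\emph{Counting.} All elements of rank $j$ lie above the same number $n_j$ of atoms. This is clear for $j\le1$. If an element of rank $j+1$ has $n$ atoms, then counting independent $j$-tuples of them gives
\[
\prod_{s<j}(n-n_s)=R_{j+1}\prod_{s<j}(n_j-n_s),
\]
which determines $n$. Hence an interval from rank $j-1$ to rank $j+1$ has exactly $m_j=\frac{n_{j+1}-n_{j-1}}{n_j-n_{j-1}}\ge2$ middle elements. In an element of rank $j+1$, each hyperplane therefore meets exactly a fraction
\[
\theta_j=\frac{R_j(m_j-1)}{R_{j+1}-1}
\]
of the other hyperplanes in rank $j-1$. Since $\theta_j\le1$, the $R_j$ are increasing.

\emph{Comparing walks.} Fix $1\le j<d$. Let $L=U_{j-1}D_j$ and $\kappa=1/R_{j+1}\le1/2$. Write $D_{j+1}U_j=\kappa I+(1-\kappa)M$, where $M$ moves up and then down to a different element. Evaluating \eqref{eq:eposet} on constants and on a diagonal entry gives
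\[
|1-r_j-\delta_j|\le\gamma,\qquad|\kappa-r_j-\delta_jL(y,y)|\le\gamma .
\]
Since $L(y,y)\le\gamma$, we get $|\delta_j|\le2$, and then $|r_j-\kappa|\le3\gamma$ and $|\delta_j-(1-\kappa)|\le4\gamma$. Hence $\norm{M-L}\le16\gamma$.

\emph{Modularity.} Every diagonal entry of $D_jMU_{j-1}$ equals $\theta_j/R_j^2$. Every diagonal entry of $D_jLU_{j-1}=(D_jU_{j-1})^2$ is at least $1/R_j^2$. So $1-\theta_j\le16\gamma R_j^2<1/R_{j+1}$. As $\theta_j$ is a fraction with denominator $R_{j+1}-1$, this forces $\theta_j=1$.

Thus the geometric lattice below each maximal element is also lower semimodular, and so it is modular. Such a lattice is a product of a Boolean lattice and irreducible projective geometries \cite{Birk}. All of its lines have $R_2$ points, while a nontrivial product has a line with two points. So if $R_2=2$ the lattice is Boolean, and otherwise it is an irreducible projective geometry. In the first case $X$ is a simplicial complex, because the existence of meets implies that elements are determined by their atoms. In the second, $d\ge4$ and the theorems of Veblen--Young and Wedderburn show that $X$ is Grassmannian with $q=R_2-1$.

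\emph{Links.} Let $x\in X(j-1)$, and write $\pi(x)$ for its probability. Let $h$ be supported on the elements covering $x$, with mean zero and norm one in the link. Its squared norm in $X$ is $R_j\pi(x)$. Since $\theta_j=1$, we have $\ip{h,Mh}=\pi(x)\ip{h,M_xh}_{X_x}$. Any other element of rank $j-1$ lies below at most one element of the support of $h$, so non-laziness gives $0\le\ip{h,Lh}\le\gamma\norm h_2^2$. Therefore $|\ip{h,M_xh}_{X_x}|\le17\gamma R_j$.
\end{proof}

\end{document}
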